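\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}

\title[A Lebesgue component for quantum cat maps]{A Lebesgue component for semiclassical measures of higher dimensional quantum cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that all powers of $A\in\Sp(2n,\Z)$ have irreducible characteristic polynomials and that the eigenvalues of $A$ have at least three absolute values. We prove that every semiclassical measure of the associated quantum cat map dominates one half of Lebesgue measure. For $n\geq2$ this applies to all matrices for which Dyatlov and J\'ez\'equel proved full support, and it makes the constant in their lower bound explicit. For $n=1$ the statement fails: we construct singular semiclassical measures. We also give a version for arbitrary $A$. It implies that for ergodic $A$ the support of a semiclassical measure contains a translate of a subtorus of dimension at least $n$, which is optimal.
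\end{abstract}

\maketitle

\section{Introduction}

How small can a chaotic eigenfunction be on a fixed open set? For the quantum cat map associated to $A\in\Sp(2n,\Z)$, Dyatlov--J\'ez\'equel~\cite{DJ} proved that eigenfunctions $u$ satisfy
\begin{equation}\label{e:DJ}
\|u\|\leq C_a\|\Op(a)u\|\quad\text{for every}\quad a\in C^\infty(\T^{2n}),\ a\not\equiv0,
\end{equation}
uniformly in the semiclassical limit. They assumed that the characteristic polynomial of $A$ is irreducible over $\Q$ and that only one eigenvalue, counted with multiplicity, has the largest absolute value. The case $n=1$ is due to Schwartz~\cite{Sch}. Kim~\cite{Kim} later obtained the same conclusion assuming only that
\begin{equation}\label{e:irred}
\text{the characteristic polynomial of $A^m$ is irreducible over $\Q$ for all $m\geq1$.}
\end{equation}

These results rely on the fractal uncertainty principle~\cite{BD,Coh}. They say that limits of eigenfunctions have full support, but they allow such a limit to be singular. Here we show that, under the assumptions of~\cite{DJ} with $n\geq2$, at least half of every limit is Lebesgue measure. Our method is different and rests on classical facts about Fourier coefficients of measures on the circle.

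\subsection{Setting and lower bounds on eigenfunctions}

We use the setting of~\cite[\S2.2]{DJ}. For $N\geq1$ and $\theta\in\T^{2n}$ satisfying the quantization condition given there, $\mathcal H_N(\theta)$ is the $N^n$-dimensional space of quantum states, $\Op=\Op_{N,\theta}$ is the Weyl quantization, and $M=M_{N,\theta}$ is the unitary quantization of $A$. Thus
\[
M^{-1}\Op(a)M=\Op(a\circ A).
\]
Put $\mathbf r_M(u):=\min_{|z|=1}\|Mu-zu\|$. We call $\mu$ a \emph{logarithmic semiclassical measure} if there are $N_j\to\infty$ and unit vectors $u_j\in\mathcal H_{N_j}(\theta_j)$ such that
\begin{equation}\label{e:log}
\mathbf r_M(u_j)\log N_j\to0,\qquad
\langle\Op(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for all }a\in C^\infty(\T^{2n}).
\end{equation}
Such a $\mu$ is an $A$-invariant probability measure. If the $u_j$ are eigenfunctions, it is a \emph{semiclassical measure}. Our main result uses the condition
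\begin{equation}\label{e:three}
\text{the eigenvalues of $A$ have at least three distinct absolute values.}
\end{equation}

\begin{theo}\label{t:basic}
Assume \eqref{e:irred} and \eqref{e:three}. Then every logarithmic semiclassical measure satisfies
\[
\mu\geq\tfrac12\Leb.
\]
Consequently, if $a\in C^\infty(\T^{2n})$ and $0<c<\|a\|_{L^2}/\sqrt2$, there is $C$ such that for all large $N$ and all $u\in\mathcal H_N(\theta)$
\begin{equation}\label{e:basic}
c\|u\|\leq\|\Op(a)u\|+C\mathbf r_M(u)\log N.
\end{equation}
\end{theo}

For $n\geq2$ the assumptions of~\cite{DJ} imply both hypotheses. Indeed, if $\lambda_+$ is the leading eigenvalue, then the characteristic polynomial of $A^m$ is a power of the minimal polynomial of $\lambda_+^m$ and has $\lambda_+^m$ as a simple root. This gives \eqref{e:irred}. The eigenvalues other than $\lambda_+^{\pm1}$ supply a third absolute value. So in \eqref{e:DJ} one may take any $C_a>\sqrt2/\|a\|_{L^2}$. By quantum ergodicity, this is within a factor $\sqrt2$ of the best possible constant.

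\subsection{Further results}

We next remove the assumptions on $A$. A logarithmic semiclassical measure for $A$ is also one for each power of $A$. Passing to a power, we lose no generality by assuming that
\begin{equation}\label{e:TF}
\text{the eigenvalues of $A$ generate a torsion-free subgroup of $\C^\times$.}
\end{equation}
For a monic irreducible factor $P$ of the characteristic polynomial, put $V_P:=\ker P(A)^{2n}\subset\Q^{2n}$, and let $P^*$ be the factor whose roots are the inverses of those of $P$. We identify a subtorus $S\subset\T^{2n}$ with its rational tangent space and write $d_P(S):=\dim(S\cap V_P)$. Finally, $\mu=\int\mu_x\,d\mu(x)$ denotes the ergodic decomposition.

\begin{theo}\label{t:general}
Assume \eqref{e:TF} and let $\mu$ be a logarithmic semiclassical measure. There are $A$-invariant subtori $S(x),\widetilde S(x)$, depending measurably on $x$, such that for almost every $x$ the measure $\mu_x$ is invariant under translation by $S(x)$, and $\supp\mu_x$ contains a translate of $\widetilde S(x)$. Moreover, for every irreducible factor $P\neq z-1$:
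\begin{enumerate}
\item we have
\begin{equation}\label{e:general}
\int d_P(\widetilde S(x))+d_{P^*}(\widetilde S(x))\,d\mu(x)\geq\dim V_P;
\end{equation}
\item if the roots of $P$ have at least three absolute values, then \eqref{e:general} also holds with $S$ in place of $\widetilde S$.
\end{enumerate}
\end{theo}

For a factor $P$ containing a leading eigenvalue, part (1) recovers \cite[Theorem~4]{DJ} and \cite[Theorem~1.1]{Kim}, the latter without its diagonalizability assumption. It also controls all the slower factors at the same time. We record three consequences.

\begin{theo}\label{t:cor}
Let $\mu$ be a logarithmic semiclassical measure for $A\in\Sp(2n,\Z)$.
\begin{enumerate}
\item If no eigenvalue of $A$ is a root of unity, then $\supp\mu$ contains a translate of a subtorus of dimension at least $n$.
\item If no irreducible factor of the characteristic polynomial has roots with exactly two absolute values, then $h_{\mathrm{KS}}(\mu)\geq\frac12h_{\mathrm{top}}(A)$.
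\item Let $A=A_1\oplus A_2$, where each $A_i\in\Sp(2n_i,\Z)$ satisfies \eqref{e:irred}. Suppose that the spectral radii satisfy $\varrho(A_1)^b=\varrho(A_2)^a$ for positive integers $a,b$ with $a+b$ odd. Then $\supp\mu=\T^{2n}$.
\end{enumerate}
\end{theo}

Part (3) gives \eqref{e:DJ} for reducible matrices such as $B\oplus B^2$ with $B\in\Sp(2,\Z)$ hyperbolic. In contrast, full support can fail for $B\oplus B$, see~\cite[Theorem~1.4]{Kim}.

For $A=\operatorname{diag}(B,B^{-T})$, Haar measure on a Lagrangian subtorus is a semiclassical measure, see~\cite{Kel} and \cite[\S A.2]{DJ}. Hence the bounds in Theorem~\ref{t:general} and in Theorem~\ref{t:cor}(1),(2) cannot be improved in general. Our last result shows that \eqref{e:three} cannot be dropped from Theorem~\ref{t:basic}.

\begin{theo}\label{t:singular}
Every hyperbolic $A\in\Sp(2,\Z)$ has a semiclassical measure which is singular with respect to Lebesgue measure.
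\end{theo}

One would like to know whether $\mu=\Leb$ under the assumptions of Theorem~\ref{t:basic}, which is quantum unique ergodicity. We neither prove nor disprove this, and we do not know whether $\frac12$ is optimal there. Our proofs give no bound on $C$ or on the threshold for $N$ in \eqref{e:basic}.

\subsection{Overview of history}

For $n=1$, Faure--Nonnenmacher--De Bi\`evre~\cite{FND} constructed the semiclassical measure $\frac12(\delta_0+\Leb)$, using the short quantum periods of Bonechi--De Bi\`evre~\cite{BDB}. Faure--Nonnenmacher~\cite{FN} showed that the atomic part of a semiclassical measure never outweighs its Lebesgue part.

The closest precedent for Theorem~\ref{t:basic} is the work of Rivi\`ere--Wolf~\cite{RW}. They obtain a Lebesgue component of weight at least $\frac12$, and a version for reducible matrices, for \emph{joint} eigenfunctions of a quantized $\Z^r$-action with $r\geq2$. We require no additional symmetry. Equidistribution in higher dimensions is known, under suitable assumptions on $A$, for Hecke eigenfunctions~\cite{Kel}, along a density one set of $N$~\cite{KORS}, and along certain prime powers~\cite{BS}.

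The bound in Theorem~\ref{t:cor}(2) was conjectured by Anantharaman--Koch--Nonnenmacher~\cite{AKN}. Rivi\`ere~\cite{Riv} proved that if $1$ is not an eigenvalue, then semiclassical measures have entropy at least $\sum_\lambda\max(\log|\lambda|-\frac12\log\varrho(A),0)$, summed over the eigenvalues. This is the conjectured bound when they have exactly two absolute values. Together with Theorem~\ref{t:cor}(2), it settles the conjecture for all $A$ satisfying \eqref{e:irred}.

\subsection{Outline of the proof}

As in \cite{FN,AKN,DJ}, we compare a state with its evolution by the Ehrenfest time $\log N/\log\varrho(A)$. We first let $N\to\infty$. The Fourier modes at the two times become two commutative families of operators $X_k,Y_l$, and
\[
X_kY_{A^sl}=e^{2\pi i\varphi(s)}Y_{A^sl}X_k,\qquad\varphi(s)=\sum_{|\lambda|=\varrho(A)}b_\lambda\lambda^s.
\]
Suppose that the non-Lebesgue part of $\mu$ has mass greater than $\frac12$. Then the corresponding parts of the state at the two times overlap. This forces $f=e^{2\pi i\varphi}f'$, where $f,f'$ are Fourier transforms of measures on the circle and $f$ has nonzero mean. Since $\varphi(s)\to0$ as $s\to-\infty$, we can deduce that a multiple of $\varphi(s)$ tends to $0$ modulo $1$ as $s\to+\infty$. The deduction adapts the translation argument of Helson~\cite{Hel}. The classical argument of Pisot and Vijayaraghavan then shows that all the non-leading eigenvalues lie inside the unit circle, contrary to \eqref{e:three}.

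For supports, we condition the $Y$-observables on the value of the $X$-observables. This gives distributions with constraints on both support and spectrum, to which we apply a unique continuation lemma.

\subsection{Structure of the paper}

\begin{itemize}
\item \S\ref{s:prelim} collects facts on quantization, subtori, and harmonic analysis.
\item \S\ref{s:proofs} reduces Theorems~\ref{t:basic}--\ref{t:cor} to Propositions~\ref{p:tame} and~\ref{p:support}.
\item \S\ref{s:tame} proves Proposition~\ref{p:tame}, which completes the proof of Theorem~\ref{t:basic}.
\item \S\ref{s:support} proves Proposition~\ref{p:support}.
\item Appendix~\ref{s:singular} proves Theorem~\ref{t:singular}.
\end{itemize}

\noindent\textbf{Notation:} $e(s):=e^{2\pi is}$, and $\|s\|$ is the distance to $0$ for $s\in\R/\Z$.

\section{Preliminaries}\label{s:prelim}

\subsection{Quantization on the torus}

Let $\sigma$ be the symplectic form and put $e_k(x):=e(\sigma(k,x))$ for $k\in\Z^{2n}$. By \cite[\S\S2.1.2, 2.2]{DJ}, the operators $\Op(e_k)$ are unitary and
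\begin{equation}\label{e:weyl}
\Op(e_k)\Op(e_l)=e\Big(\frac{\sigma(k,l)}{2N}\Big)\Op(e_{k+l}),\qquad M\Op(e_k)M^{-1}=\Op(e_{Ak}).
\end{equation}
We also use that $\Op(a)^*\Op(a)=\Op(|a|^2)+O(N^{-1})$, and the G\r arding inequality $\Op(a)\geq-O(N^{-1})$ for $a\geq0$.

\subsection{Invariant subtori}\label{s:subtori}

We assume \eqref{e:TF} until the end of \S\ref{s:support}. Then $\lambda\mapsto\lambda^d$ is injective on the spectrum, so $\Q[A^d]=\Q[A]$ for $d\geq1$. In particular, a subtorus invariant under a power of $A$ is invariant under $A$. An invariant rational subspace is the direct sum of its intersections with the $V_P$. The form $\sigma$ pairs $V_P$ perfectly with $V_{P^*}$, and $V_P$ is orthogonal to all the other summands. We write $V_1:=V_{z-1}$.

Let $K_x$ be the closure of the orbit of $x$. For almost every $x$ with respect to any invariant measure, $K_x$ equals both $\supp\mu_x$ and the set $K_x^-$ of limit points of the backward orbit. Put
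\[
c_k(x):=\int e_k\,d\mu_x,\qquad W(x):=\operatorname{Span}_\Q\{k:c_k(x)\neq0\},\qquad S(x):=W(x)^{\perp\sigma}.
\]
The subtorus $S(x)$ is $A$-invariant, and translations by $S(x)$ preserve $\mu_x$.

The rest of this subsection is needed only for the statements about supports. Let $\T$ be the quotient of $\T^{2n}$ by an invariant subtorus. Let $\T^e\subset\T$ be the subtorus tangent to the generalized eigenspaces with eigenvalues other than $1$. The map $A$ is mixing on each invariant subtorus of $\T^e$.

\begin{defi}
A set $C\subset\T$ is \emph{neutral} if it is the sum of a finite subgroup and the projection of a compact set of vectors with bounded $A$-orbits. A nonempty closed invariant set $K\subset\T$ is \emph{reduced} if there are no nontrivial invariant subtorus $T\subset\T^e$ and neutral $C$ with $K+T\subset K+C$.
\end{defi}

Suppose that $K_x$ is reduced. Then so is $K_{qx}$ for each integer $q\geq1$, because the preimage of a neutral set under multiplication by $q$ is contained in a neutral set. So is $K_{x+c}$ for each vector $c$ with bounded orbit, because $K_{x+c}\subset K_x+C$ and $K_x\subset K_{x+c}-C$ with $C$ neutral.

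\begin{lemm}\label{l:reduced}
1. If $x$ is recurrent and $x+T\subset K_x$ for some nontrivial subtorus $T\subset\T^e$, then $K_x$ is not reduced.

2. For each nonempty closed invariant $K\subset\T$ there is an invariant subtorus $S\subset\T^e$ such that $K$ contains a translate of $S$ and the image $K/S\subset\T/S$ is reduced.
\end{lemm}

\begin{proof}
1. Take $T$ of maximal dimension. Choose distinct $t_i$ such that $A^{t_i}x\to x$ and $A^{t_i}T$ converges in the Hausdorff metric to a subtorus $T'$. Then $x+T'\subset K_x$. Since $\T/T'$ has no small subgroups, $A^{t_i}T\subset T'$ for large $i$, with equality by maximality. Thus $T$ is invariant under a power of $A$, hence under $A$. It follows that $K_x+T=K_x$.

2. We first claim that if $C$ is neutral and $K+C$ contains a translate $y+T$ of an invariant subtorus $T\subset\T^e$, then $K$ contains a translate of $T$. Given $\varepsilon>0$, cover $C$ by finitely many compact sets $C_i$ with $\operatorname{diam}A^tC_i\leq\varepsilon$ for all $t$. By Baire's theorem, some $K+C_i$ contains a nonempty open subset of $y+T$. By mixing, the image of this subset under a large power $A^t$ is $\varepsilon$-dense in $A^ty+T$. So a translate of $T$ lies within distance $2\varepsilon$ of $K$, and the claim follows by compactness.

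Now take an invariant $S\subset\T^e$ of maximal dimension with the following property: whenever $K+S$ contains a translate of an invariant subtorus of $\T^e$, so does $K$, for the same subtorus. The trivial subtorus has this property, so $S$ exists, and $K$ contains a translate of $S$. Suppose that $K/S+T/S\subset K/S+C$ with $C$ neutral and $S\subsetneq T\subset\T^e$ invariant. If $K+T$ contains a translate of an invariant $T'\subset\T^e$, then $K/S+C$ contains a translate of $(T'+T)/S$. By the claim so does $K/S$, and hence $K$ contains a translate of $T'+T$. Thus $T$ has the property too, which contradicts maximality.
\end{proof}

Define $\widetilde S(x)$ by applying part 2 to $K_x\subset\T^{2n}$, taking the first admissible subtorus in a fixed enumeration. The conditions involved are Borel in $K_x$, so $\widetilde S$ is measurable, and $\widetilde S(Ax)=\widetilde S(x)$.

\subsection{Fourier--Stieltjes transforms}\label{s:FS}

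Let $\mathcal B$ be the space of sequences $f(s)=\int z^s\,dm(z)$, $s\in\Z$, where $m$ is a complex measure on the unit circle. We use the following facts, see~\cite{Kat}.
\begin{itemize}
\item $\mathcal B$ is a unital Banach algebra under pointwise multiplication and is closed under conjugation. It contains $s\mapsto\langle U^sv,v'\rangle$ for each unitary $U$.
\item Averages of $f$ over intervals of length $L$ converge, uniformly in the interval, to the \emph{mean} $m(\{1\})$ as $L\to\infty$.
\item (Wiener) We have $f=f_{\mathrm{ap}}+f_0$, where $f_{\mathrm{ap}}$ is almost periodic and the averages of $|f_0|$ tend to $0$ uniformly.
\item (F.~and M.~Riesz) If $f(s)=0$ for $s<0$, then $m$ is absolutely continuous. Subtracting a continuous density, we get the same conclusion when $\sum_{s<0}|f(s)|<\infty$.
\end{itemize}

\section{Proofs of Theorems \ref{t:basic}--\ref{t:cor}}\label{s:proofs}

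\subsection{The limiting operators}

Let $u_j$ and $\mu$ satisfy \eqref{e:log}. Multiplying the quantum maps $M_j$ by unit scalars, we may assume that $\|M_ju_j-u_j\|=o(1/\log N_j)$. Fix a free ultrafilter, along which all limits in $j$ are taken. Let $\mathcal H$ be the ultraproduct of the spaces $\mathcal H_{N_j}(\theta_j)$. It is the Hilbert space of bounded sequences $(v_j)$ modulo null sequences, with inner product $\lim\langle v_j,v_j'\rangle$. Put
\[
u:=(u_j),\qquad U:=(M_j),\qquad X_k:=(\Op_{N_j,\theta_j}(e_k)).
\]
By \eqref{e:weyl}, $k\mapsto X_k$ is a unitary representation of $\Z^{2n}$. The spectral theorem therefore defines $X(f)$ for bounded Borel functions $f$ on $\T^{2n}$, with $X(e_k)=X_k$. We have
\[
Uu=u,\qquad U^{-1}X(f)U=X(f\circ A),\qquad\langle X(f)u,u\rangle=\int f\,d\mu.
\]

Let $\mathbf t=(t_j)$ be integers with $t_j=O(\log N_j)$. The operator $U^{\mathbf t}:=(M_j^{t_j})$ commutes with $U$ and fixes $u$. So $Y(f):=U^{\mathbf t}X(f)U^{-\mathbf t}$ has the same properties as $X(f)$. Writing $Y_l:=Y(e_l)$, we get from \eqref{e:weyl}
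\begin{equation}\label{e:omega}
X_kY_l=e(\omega(k,l))Y_lX_k,\qquad\omega(k,l):=\lim\frac{\sigma(k,A^{t_j}l)}{N_j}\in\R/\Z.
\end{equation}
The form $\omega$ is biadditive and $\omega(Ak,Al)=\omega(k,l)$. It vanishes if $k$ or $l$ lies in $V_1$, since $A^t$ grows polynomially on $V_1$.

\subsection{Tame sequences and the key statements}

Let $R$ be the minimal polynomial of $A$ with all factors $z-1$ removed, and let $D:=\deg R$. We may assume $D\geq1$. No root of $R$ is a root of unity. Let $\alpha$ be the shift, $(\alpha\varphi)(s):=\varphi(s+1)$. A sequence $\varphi$ on $\Z$ with values in $\R$ or $\R/\Z$ is a \emph{solution} if $R(\alpha)\varphi=0$. Since $R(A)l\in V_1$, each sequence
\[
\omega_{k,l}(s):=\omega(k,A^sl)
\]
is a solution.

\begin{defi}
A solution $\varphi:\Z\to\R/\Z$ is \emph{tame} if for some integer $q\geq1$
\begin{equation}\label{e:tame}
q\varphi=\beta+\tau\bmod1,
\end{equation}
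where $\beta,\tau$ are real solutions, $\beta$ is bounded, $\tau(s)\to0$ as $s\to-\infty$, and $\tau(s)\to0$ modulo $1$ as $s\to+\infty$.
\end{defi}

Tame solutions form a group, and $\varphi$ is tame if a nonzero multiple of it is. Given $q\varphi$, the decomposition \eqref{e:tame} is unique, even without the condition at $+\infty$. Indeed, suppose $\beta+\tau=0\bmod1$. Then $e(\beta)$ is almost periodic and tends to $1$ at $-\infty$, so $\beta$ is integer valued. A bounded integer solution is periodic, hence zero. Then $\tau$ is integer valued, so it vanishes near $-\infty$ and therefore everywhere.

The following is proved in \S\ref{s:tame}.

\begin{prop}\label{p:tame}
Let $\varphi:\Z\to\R/\Z$ be a solution. Suppose that $w\in\mathcal B$ is nonnegative, has positive mean, and satisfies $we(\varphi)\in\mathcal B$. Then $\varphi$ is tame.
\end{prop}

We apply it to invariant Borel sets $E_1,E_2\subset\T^{2n}$ such that
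\begin{equation}\label{e:overlap}
\langle X(\one_{E_1})u,Y(\one_{E_2})u\rangle\neq0.
\end{equation}

\begin{lemm}\label{l:tame}
Assume \eqref{e:overlap}. Let $W_1,W_2$ be rational subspaces with $W_i\subset W(x)+V_1$ for almost every $x\in E_i$. Then $\omega_{k,l}$ is tame for all integer vectors $k\in W_1$, $l\in W_2$.
\end{lemm}

\begin{proof}
1. Split $E_i$ into countably many invariant Borel sets, on each of which $|c_k|\geq\delta$ for some $\delta>0$ and all $k$ in a finite set $F_i$ with $W_i\subset\operatorname{Span}F_i+V_1$. Some pair of pieces satisfies \eqref{e:overlap}, and we replace $E_1,E_2$ by this pair. By biadditivity it suffices to treat $k\in F_1$, $l\in F_2$.

2. The vectors $v_1:=X(\one_{E_1}/c_{-k})u$ and $v_2:=Y(\one_{E_2}/c_l)u$ are fixed by $U$. By the mean ergodic theorem, the projections of $X_{-k}v_1$ and $Y_lv_2$ onto the fixed space of $U$ are $X(\one_{E_1})u$ and $Y(\one_{E_2})u$. Thus
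\[
f(s):=\langle U^sY_lv_2,X_{-k}v_1\rangle=\langle X_kY_{A^sl}v_2,v_1\rangle
\]
lies in $\mathcal B$ and has nonzero mean. By \eqref{e:omega},
\[
f=e(\omega_{k,l})f',\qquad f'(s):=\langle X_kv_2,U^sY_{-l}v_1\rangle,\qquad f'\in\mathcal B.
\]
Hence $w:=|f|^2\in\mathcal B$ has positive mean and $we(\omega_{k,l})=f\overline{f'}\in\mathcal B$. Proposition~\ref{p:tame} finishes the proof.
\end{proof}

For supports we need a stronger conclusion, which is proved in \S\ref{s:support}.

\begin{prop}\label{p:support}
Assume \eqref{e:overlap}. Let $S_1,S_2$ be invariant subtori such that $K_x/S_i$ is reduced for all $x\in E_i$. Then for all integer vectors $k\in S_1^{\perp\sigma}$, $l\in S_2^{\perp\sigma}$, the sequence $\omega_{k,l}$ is tame with $\tau=0$.
\end{prop}

\subsection{Orthogonality at the Ehrenfest times}

For an irreducible factor $P\neq z-1$, let $\varrho_P$ be the largest absolute value of its roots. By Kronecker's theorem $\varrho_P>1$.

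\begin{lemm}\label{l:orth}
Assume that $t_j-\log N_j/\log\varrho_P$ is bounded. Let $S_1,S_2$ be invariant subtori with $d_P(S_1)+d_{P^*}(S_2)<\dim V_P$. Then $X(\one_{E_1})u\perp Y(\one_{E_2})u$ in each of the following cases:
\begin{enumerate}
\item $E_i=\{x:\widetilde S(x)=S_i\}$;
\item $E_i=\{x:S(x)=S_i\}$, and $P$ has a root $\lambda$ with $1\leq|\lambda|<\varrho_P$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Put $W_i:=S_i^{\perp\sigma}$. The spaces $W_1\cap V_{P^*}$ and $W_2\cap V_P$ have codimensions $d_P(S_1)$ and $d_{P^*}(S_2)$ in $V_{P^*}$ and $V_P$. So there are integer vectors $k\in W_1$, $l\in W_2\cap V_P$ with $\sigma(k,l)\neq0$. Replace $l$ by $P(A)^il$, where $i$ is maximal such that $s\mapsto\sigma(k,A^sP(A)^il)$ is not identically zero. Then
\[
\sigma(k,A^sl)=\sum_{P(\lambda)=0}a_\lambda\lambda^s.
\]
This sequence is rational and $P$ is irreducible, so the $a_\lambda$ are Galois conjugates of each other and none of them is zero. Therefore $\omega_{k,l}=b\bmod1$, where
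\[
b(s):=\sum_{P(\lambda)=0}b_\lambda\lambda^s,\qquad b_\lambda:=\lim\frac{a_\lambda\lambda^{t_j}}{N_j},
\]
and $b_\lambda\neq0$ exactly when $|\lambda|=\varrho_P$. In particular $b$ is a nonzero real solution which tends to $0$ at $-\infty$.

2. Suppose that \eqref{e:overlap} holds. By Proposition~\ref{p:support} in case (1) and Lemma~\ref{l:tame} in case (2), $\omega_{k,l}$ is tame. By uniqueness in \eqref{e:tame}, $\tau=qb$. In case (1) this contradicts $\tau=0$.

In case (2), let $m(s)$ be the integer nearest to $qb(s)$. Then $m(s)-qb(s)\to0$ as $s\to+\infty$, so the integer $P(\alpha)m(s)$ vanishes for large $s$. For such $s$ we can write $m(s)=\sum m_\lambda\lambda^s$, and the $m_\lambda$ are Galois conjugates of each other. The convergence forces $m_\lambda=qb_\lambda$ whenever $|\lambda|\geq1$. So some but not all of the $m_\lambda$ vanish, a contradiction.
\end{proof}

\subsection{Proofs of the theorems}

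Let $\xi_1=X(\one_{E_1})u$ and $\xi_2=Y(\one_{E_2})u$. Since $\langle u,\xi_i\rangle=\|\xi_i\|^2=\mu(E_i)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
\xi_1\perp\xi_2\quad\Longrightarrow\quad\mu(E_1)+\mu(E_2)\leq1,\text{ with equality only if }\xi_1+\xi_2=u.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Put $d:=\dim V_P$ and $t_j:=\lfloor\log N_j/\log\varrho_P\rfloor$. There are countably many subtori, so Lemma~\ref{l:orth} and \eqref{e:CS} give for $0\leq i<d$
\[
\mu\{d_P(\widetilde S)\leq i\}+\mu\{d_{P^*}(\widetilde S)\leq d-1-i\}\leq1.
\]
Summing over $i$, we get $2d-\int d_P(\widetilde S)+d_{P^*}(\widetilde S)\,d\mu\leq d$, which is \eqref{e:general}.

Suppose that the roots of $P$ have three absolute values. Then two of these values are at least $1$, or two are at most $1$. The inequality \eqref{e:general} is symmetric in $P$ and $P^*$, so we may assume the former. The same argument now applies to $S$, by case (2) of Lemma~\ref{l:orth}.
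\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:basic}]
Pass to a power satisfying \eqref{e:TF}. Its characteristic polynomial $P=P^*$ is irreducible, so $S(x)$ is either trivial or $\T^{2n}$. In the second case $\mu_x=\Leb$. By Theorem~\ref{t:general}(2) this case has probability at least $\frac12$, so $\mu\geq\frac12\Leb$.

If \eqref{e:basic} fails, there are $N_j\to\infty$ and unit vectors $u_j$ with $\|\Op(a)u_j\|+j\,\mathbf r_M(u_j)\log N_j<c$. A subsequence converges to a logarithmic semiclassical measure with $\int|a|^2\,d\mu\leq c^2<\frac12\|a\|_{L^2}^2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cor}]
In each part we may pass to a power satisfying \eqref{e:TF}.

1. Summing \eqref{e:general} over $P$ gives $\int\dim\widetilde S\,d\mu\geq n$. It remains to note that $\supp\mu_x\subset\supp\mu$ for almost every $x$.

2. Put $\gamma_P:=(\deg P)^{-1}\sum_{P(\lambda)=0}\max(\log|\lambda|,0)$. Then $\gamma_P=\gamma_{P^*}$, and Haar measure on an invariant subtorus $S$ has entropy $\sum_Pd_P(S)\gamma_P$. By the addition theorem for compact group extensions~\cite{Tho}, the entropy of $\mu_x$ is at least that of Haar measure on $S(x)$. Integrate in $x$ and use Theorem~\ref{t:general}(2), which applies to every $P$ with $\gamma_P\neq0$.

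3. Let $P_i=P_i^*$ be the characteristic polynomial of $A_i$, and write $\log\varrho_{P_1}=a\chi$, $\log\varrho_{P_2}=b\chi$. Then $P_1\neq P_2$, so the only invariant rational subspaces are sums of the $V_{P_i}$. Suppose that $\supp\mu\neq\T^{2n}$. Then the sets $E_i:=\{d_{P_i}(\widetilde S)=0\}$ cover almost every point. Put $\xi_i:=X(\one_{E_i})u$ and $\mathbf r:=(\lfloor\log N_j/(ab\chi)\rfloor)$. Lemma~\ref{l:orth} gives $\xi_1\perp U^{b\mathbf r}\xi_1$ and $\xi_2\perp U^{a\mathbf r}\xi_2$. By \eqref{e:CS}, $\mu(E_1)=\mu(E_2)=\frac12$ and
\[
u=\xi_1+\xi_2=\xi_1+U^{b\mathbf r}\xi_1=\xi_2+U^{a\mathbf r}\xi_2.
\]
So the unit vector $\eta:=\xi_1-\xi_2$ satisfies $U^{a\mathbf r}\eta=U^{b\mathbf r}\eta=-\eta$. Then $U^{ab\mathbf r}\eta$ equals both $(-1)^a\eta$ and $(-1)^b\eta$, a contradiction.
\end{proof}

\section{Phases of Fourier--Stieltjes transforms}\label{s:tame}

In this section we prove Proposition~\ref{p:tame}. Let $\mathcal X$ be the group of $\R/\Z$-valued solutions. Since $R$ is monic and $R(0)=\pm1$, initial values identify $\mathcal X$ with $\T^D$, and $\alpha$ is an automorphism of $\mathcal X$. We use two observations.

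\begin{enumerate}
\item[(a)] For each $d\geq1$ there is $q(d)\geq1$ such that $q(d)\psi=0$ whenever $\psi\in\mathcal X$ vanishes on a progression $s,s+d,\dots,s+(D-1)d$. Indeed, distinct roots of $R$ have distinct $d$-th powers, so a real solution vanishing on such a progression is zero. Hence the homomorphism $\mathcal X\to\T^D$, $\psi\mapsto(\psi(id))_{0\leq i<D}$, has finite kernel.
\item[(b)] Let $1/(2\delta_0)$ be the sum of the absolute values of the coefficients of $R$. If $\psi\in\mathcal X$ and $\|\psi\|\leq\delta_0$ on $\Z$ or on a half-line, then the smallest real lift of $\psi$ satisfies the recurrence there. Indeed, applying $R(\alpha)$ to the lift gives integers of absolute value at most $\frac12$.
\end{enumerate}

\subsection{Removing the almost periodic part}

\begin{lemm}\label{l:ap}
Under the assumptions of Proposition~\ref{p:tame}, there are $q\geq1$ and a bounded real solution $\beta$ such that $\{0\}$ is the only minimal subset of the orbit closure of $\varphi_1:=q\varphi-\beta\in\mathcal X$.
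\end{lemm}

\begin{proof}
1. By Wiener's decomposition there are a compact abelian group $G$, a homomorphism $\iota:\Z\to G$ with dense image, and $W,F\in C(G)$ such that the averages of $|w-W\circ\iota|$ and $|we(\varphi)-F\circ\iota|$ tend to $0$ uniformly. Since $w$ has positive mean, $W\not\equiv0$.

Let $\Omega\subset G\times\mathcal X$ be the orbit closure of $(0,\varphi)$ under $(g,\psi)\mapsto(g+\iota(1),\alpha\psi)$. The averages of the continuous function $|F(g)-W(g)e(\psi(0))|$ along this orbit tend to $0$ uniformly. So this function has integral $0$ against every invariant probability measure on $\Omega$, and it vanishes on every minimal subset of $\Omega$.

2. Choose $d\geq1$ with $\iota(d)$ so close to $0$ that, for some nonempty open $O\subset G$, the function $W$ has no zeros on $O+\iota(id)$ for $0\leq i<D$. Let $(g,\psi)$ and $(g,\psi')$ each lie in a minimal subset of $\Omega$. By Step 1, $\psi(s)=\psi'(s)$ whenever $W(g+\iota(s))\neq0$. Taking $s$ with $g+\iota(s)\in O$ and using (a), we get $q\psi=q\psi'$ with $q:=q(d)$.

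Each minimal subset is compact and projects onto $G$. So there is a continuous map $\Psi:G\to\mathcal X$ such that $q\psi=\Psi(g)$ on all minimal subsets, and $\Psi(g+\iota(1))=\alpha\Psi(g)$.

3. Choose $d'\geq1$ with $\iota(d')$ so close to $0$ that the sequence $(\alpha^{d'}-1)\Psi(0)$ is bounded by $\delta_0$. By (b) it lifts to a bounded real solution. The operator $\alpha^{d'}-1$ is invertible on the space of bounded real solutions and has finite kernel on $\mathcal X$. Thus $\Psi(0)$ is a bounded real solution plus a torsion element. Multiplying $q$ and $\Psi$ by an integer, we may assume that $\Psi(0)=\beta\bmod1$ with $\beta$ a bounded real solution.

The equivariant map $(g,\psi)\mapsto q\psi-\Psi(g)$ sends $\Omega$ onto the orbit closure of $\varphi_1$ and sends every minimal subset to $\{0\}$. Each minimal subset of the image is the image of a minimal subset, so the lemma follows.
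\end{proof}

\subsection{Proof of Proposition~\ref{p:tame}}

We claim that $\varphi_1(s)\to0$ as $|s|\to\infty$. Granting this, (b) shows that $\varphi_1$ lifts to a real solution $\tau$ tending to $0$ at $-\infty$, and so $\varphi$ is tame. The two directions are symmetric, so suppose that $\limsup_{s\to+\infty}\|\varphi_1(s)\|>\delta$ for some $\delta\in(0,\delta_0)$.

\smallskip
1. The forward limit set of $\varphi_1$ contains a minimal set, hence contains $0$. So there are arbitrarily long intervals, arbitrarily far to the right, on which $\|\varphi_1\|\leq\delta$. Let $s_i\to\infty$ be the first times after these intervals at which $\|\varphi_1\|>\delta$. Passing to a subsequence, $\alpha^{s_i}\varphi_1\to\psi$, where
\[
\|\psi(0)\|\geq\delta,\qquad\|\psi(s)\|\leq\delta\quad\text{for }s<0.
\]
By (b), $\psi$ lifts to a real solution which is bounded on $s<0$. Such a solution is the sum of a bounded solution $\beta'$ and one which decays exponentially at $-\infty$. The orbit closure of $\beta'\bmod1$ is minimal and lies in the orbit closure of $\varphi_1$, so $\beta'=0\bmod1$ by Lemma~\ref{l:ap}. Therefore
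\begin{equation}\label{e:decay}
\|\psi(s)\|\to0\quad\text{exponentially as }s\to-\infty.
\end{equation}

2. Since $\beta\in\mathcal B$, we have $w^qe(\varphi_1)=(we(\varphi))^qe(-\beta)\in\mathcal B$. So $w^q(e(\varphi_1)-1)$ is the transform of a measure $m$. Passing to a subsequence, we may assume that $\alpha^{s_i}(w^q)\to w_\infty$ pointwise and $z^{s_i}m\to m_\infty$ weakly. The transform of $m_\infty$ is $w_\infty(e(\psi)-1)$.

By the Riemann--Lebesgue lemma, the absolutely continuous part of $m$ contributes nothing to $m_\infty$. Thus $|m_\infty|$ is dominated by the singular part of $|m|$. On the other hand, $m_\infty$ is absolutely continuous by \eqref{e:decay} and the theorem of F.~and M.~Riesz. Hence $m_\infty=0$, that is, $\psi(s)=0$ whenever $w_\infty(s)\neq0$.

\smallskip
3. The averages of $w^q$ converge uniformly to a limit, which is positive by Jensen's inequality. The bounded sequence $w_\infty$ has the same mean, so $\{w_\infty\neq0\}$ has positive density. By Szemer\'edi's theorem~\cite{Sze} it contains an arithmetic progression of length $D$. By (a), $\psi$ is a torsion element. With \eqref{e:decay} this shows that $\psi$ vanishes near $-\infty$, hence everywhere. This contradicts $\|\psi(0)\|\geq\delta$.\qed

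\section{Reduced supports}\label{s:support}

\subsection{Unique continuation}

A unit vector $\nu$ is \emph{normal} to a closed set $Z\subset\R^d$ if, for some $y_0\in Z$ and $r>0$, the open ball with center $y_0+r\nu$ and radius $r$ misses $Z$. The next lemma is a directional form of Beurling's gap theorem. Its proof follows the microlocal proof of Holmgren's theorem, due to H\"ormander, Kashiwara, and Sj\"ostrand; see \cite[\S8.5]{Hor} and~\cite{Sjo}.

\begin{lemm}\label{l:holmgren}
Let $\mathcal D=\sum_{l\in\Z^d}F_l\,e(-l\cdot y)$ be a periodic distribution on $\R^d$, let $\nu$ be normal to $\supp\mathcal D$, and let $\varepsilon>0$. Then for all large $s$ there is $l$ with $F_l\neq0$ and $|l-s\nu|<\varepsilon s$.
\end{lemm}

\begin{proof}
1. We may assume that $y_0=0$. Suppose that the conclusion fails along a sequence $s\to\infty$, and consider the entire functions
\[
G_s(z):=s^{d/2}\big\langle\mathcal D,e^{-\pi s(z-\cdot)^2}\big\rangle=\sum_lF_l\,e^{-\pi|l|^2/s}e(-l\cdot z).
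\]
For $z=a+ib$, the $l$-th term has absolute value $|F_l|\exp(\pi s|b|^2-\pi|l-sb|^2/s)$. Since $\mathcal D$ has finite order, the two formulas give, locally uniformly in $a,b\in\R^d$,
\begin{align*}
(\pi s)^{-1}\log|G_s(a+ib)|&\leq|b|^2-\dist(a,\supp\mathcal D)^2+o(1),\\
(\pi s)^{-1}\log|G_s(a+i\nu)|&\leq1-\varepsilon^2+o(1).
\end{align*}

2. Put $\rho:=\min(r,\varepsilon/2)$ and take $0<\kappa\leq\rho$. For real $a'\perp\nu$, the function
\[
\Phi(\xi,\eta):=(\pi s)^{-1}\log|G_s(a'+(\xi+i\eta)\nu)|+\xi^2-\eta^2
\]
is subharmonic on the rectangle $[-\kappa,\rho]\times[-1,1]$. For $0\leq\xi\leq\rho$ we have $\dist(a'+\xi\nu,\supp\mathcal D)\geq\xi-|a'|$. So $\Phi\leq\kappa^2+2\rho|a'|+o(1)$ on the rectangle, and $\Phi\leq-\frac34\varepsilon^2+o(1)$ on its top side. The harmonic function
\[
H(\xi,\eta):=\sin\frac{\pi(\xi+\kappa)}{\rho+\kappa}\,\sinh\frac{\pi(\eta+1)}{\rho+\kappa}\Big/\sinh\frac{2\pi}{\rho+\kappa}
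\]
is at most $1$ on the top side and vanishes on the other three. By the maximum principle,
\[
\Phi\leq\kappa^2+2\rho|a'|-\tfrac12\varepsilon^2H+o(1).
\]
Now $H(0,0)\geq c\kappa$, where $c>0$ depends only on $\rho$. Fixing $\kappa$ small, we see that $G_s\to0$ uniformly on a real neighborhood of $0$. But $G_s\to\mathcal D$ as distributions, which contradicts $0\in\supp\mathcal D$.
\end{proof}

We also need a special case of a lemma of Bony, see \cite[\S8.5]{Hor}.

\begin{lemm}\label{l:bony}
If all normals to a nonempty closed set $Z\subset\R^d$ are orthogonal to $v$, then $Z+\R v=Z$.
\end{lemm}

\begin{proof}
Let $y\in Z$ and $f(s):=\dist(y+sv,Z)^2$. The vector to $y+sv$ from a nearest point of $Z$ is orthogonal to $v$. Hence $f(s')\leq f(s)+(s'-s)^2|v|^2$ for all $s,s'$, so $f$ is constant and equal to $0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:support}}

Put $W_i:=S_i^{\perp\sigma}$ and $\T_i:=\T^{2n}/S_i$. The characters of $\T_i$ are the $e_k$ with $k\in\Lambda_i:=W_i\cap\Z^{2n}$.

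\smallskip
1. \emph{The commutation phase.} For almost every $x\in E_i$, the image of $\mu_x$ in $\T_i$ has reduced support. So it is not preserved by any nontrivial invariant subtorus of $\T_i^e$. It is preserved by the annihilator of $\{k\in\Lambda_i:c_k(x)\neq0\}$. It follows that $W_i\subset W(x)+V_1$, and Lemma~\ref{l:tame} applies.

The groups $\Lambda_i$ are finitely generated, so one integer $q$ works for all $\omega_{k,l}$. By uniqueness, the decompositions \eqref{e:tame} are biadditive in $(k,l)$ and compatible with $A$. Thus
\[
q\omega(k,l)=\sigma(k,\beta l)+\sigma(k,\tau l)\bmod1,\qquad k\in\Lambda_1,\ l\in\Lambda_2,
\]
where $\beta,\tau$ now denote linear maps from $W_2\otimes\R$ to the Lie algebra of $\T_1$. They commute with $A$ and vanish on $W_2\cap V_1$. The maps $A^s\beta$, $s\in\Z$, are bounded, and $A^{-s}\tau\to0$ as $s\to+\infty$. We assume that $\tau\neq0$ and seek a contradiction.

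\smallskip
2. \emph{Removing $q$ and $\beta$.} We keep only the $X_k$ with $k\in\Lambda_1$ and the $Y_l$ with $l\in\Lambda_2$, so that $X$ and $Y$ are spectral measures on $\T_1$ and $\T_2$. Call a $U$-fixed vector \emph{$X$-reduced} if its $X$-spectral measure is carried by points with reduced orbit closure, and define \emph{$Y$-reduced} similarly. By \eqref{e:overlap}, there are an $X$-reduced $v_1$ and a $Y$-reduced $v_2$ with $\langle v_1,v_2\rangle\neq0$.

Replacing $Y_l$ by $Y_{ql}$ preserves this property and lets us take $q=1$. Next, give the range $E$ of $\beta$ an $A$-invariant Euclidean norm. On $L^2(E)$ define
\[
X_k'f(c):=e_k(c)f(c),\qquad Y_l'f(c):=f(c+\beta l),\qquad U'f:=f\circ A^{-1},
\]
and let $\gamma(c):=e^{-|c|^2}$. Then $U'\gamma=\gamma$ and $X_k'Y_l'=e(-\sigma(k,\beta l))Y_l'X_k'$. Both spectral measures of $\gamma$ are projections of invariant Gaussian measures, so they are carried by vectors with bounded orbits. Tensor $X_k,Y_l,U,v_i$ with $X_k',Y_l',U',\gamma$. This convolves the spectral measures, and by \S\ref{s:subtori} the vectors remain reduced. We may therefore assume that
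\begin{equation}\label{e:translate}
Y_l^{-1}X(f)Y_l=X\big(f(\cdot+\tau l)\big),\qquad l\in\Lambda_2.
\end{equation}

Since $A^{-s}\tau l\to0$, we have $K^-_{x+\tau l}=K^-_x$. So the projection $\Pi:=X(\one_{\{K_x^-\text{ reduced}\}})$ commutes with $U$ and with $Y$. As $\Pi v_1=v_1$, the vector $v_0:=\Pi v_2$ is nonzero. It is both $X$-reduced and $Y$-reduced. The same holds for
\[
v:=Y(\one_Z)v_0,
\]
where $Z\subset\T_2$ is any invariant Borel set with $v\neq0$. Let $m_1,m_2$ be the $X$- and $Y$-spectral measures of $v$. They are $A$-invariant.

\smallskip
3. \emph{Conditional distributions.} Choose coordinates in which $\T_2=\R^d/\Z^d$, $\Lambda_2=\Z^d$, and $e_l(y)=e(l\cdot y)$. Let $J:L^2(m_1)\to\mathcal H$ be the isometry $f\mapsto X(f)v$, and put $F_l:=J^*Y_lv$. The norms $\|F_l\|_{L^2(m_1)}$ are bounded, so $F_l(x)$ grows at most polynomially in $l$ for almost every $x$. Thus $\mathcal D_x:=\sum_lF_l(x)e_{-l}$ is a distribution on $\T_2$. For smooth $g$ we have $\langle\mathcal D_x,g\rangle=(J^*Y(g)v)(x)$ almost everywhere. Hence
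\begin{equation}\label{e:Dx}
\supp\mathcal D_x\subset\supp m_2\ \text{ for a.e. }x,\qquad\int\langle\mathcal D_x,g\rangle\,dm_1(x)=\int g\,dm_2.
\end{equation}
The set $\Gamma:=\{x:x\in K_x^-\}$ has full $m_1$-measure. By \eqref{e:translate}, the $X$-spectral measure of $Y_lv$ is carried by $\Gamma+\tau l$, so $F_l$ vanishes almost everywhere outside this set. Therefore, for almost every $x$,
\begin{equation}\label{e:spectrum}
F_l(x)\neq0\quad\Longrightarrow\quad x-\tau l\in K^-_{x-\tau l}=K_x.
\end{equation}

4. \emph{Rescaling.} By the Jordan decomposition,
\[
A^{-t}\tau=\kappa_t(\Theta^t\tau_0+o(1))\quad\text{as }t\to+\infty,
\]
where $0<\kappa_t\to0$, $\tau_0\neq0$, and the linear map $\Theta$ generates a relatively compact group. The map $\tau_0$ vanishes on $W_2\cap V_1$ and its range is tangent to $\T_1^e$. Apply Poincar\'e recurrence to the product of $(A^{-1},m_1)$ with the rotation by $\Theta$ on the closure of this group. For almost every $x$ we get $t_i\to\infty$ with $A^{-t_i}x\to x$ and $\Theta^{t_i}\to I$.

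Let $\nu$ be normal to $\supp\mathcal D_x$ and let $a>0$. Lemma~\ref{l:holmgren} gives $l_i$ with $F_{l_i}(x)\neq0$ and $\kappa_{t_i}l_i\to a\nu$. By \eqref{e:spectrum},
\[
x-a\tau_0\nu=\lim A^{-t_i}(x-\tau l_i)\in K_x.
\]
If $\tau_0\nu\neq0$, the closure of this ray is $x+T$ for a nontrivial subtorus $T\subset\T_1^e$. Since $K_x$ is reduced, this contradicts Lemma~\ref{l:reduced}. So every normal is orthogonal to the subspace $L:=(\ker\tau_0)^\perp$, which is nonzero and tangent to $\T_2^e$. By Lemma~\ref{l:bony}, $\supp\mathcal D_x$ is invariant under $L$. If an open set $B$ misses $\supp m_2$, then $B+L$ misses almost every $\supp\mathcal D_x$, and so $m_2(B+L)=0$ by \eqref{e:Dx}. Thus $\supp m_2$ is invariant under $L$.

\smallskip
5. \emph{Conclusion.} Let $B$ range over a countable base of open sets in $\T_2$, and take $Z:=\{y:K_y\cap B=\emptyset\}$. Then $\supp m_2$ misses $B$, hence misses $B+L$. So $K_y$ misses $B+L$ for almost every $y\in Z$, with respect to the $Y$-spectral measure of $v_0$. As $L$ does not depend on $Z$, we get $K_y+L=K_y$ for almost every $y$. The identity component of the group of elements of $\T_2^e$ preserving $K_y$ is then a nontrivial invariant subtorus. This is impossible, since $v_0$ is $Y$-reduced.\qed

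\appendix

\section{A singular semiclassical measure for $n=1$}\label{s:singular}

We prove Theorem~\ref{t:singular} by combining the short periods of \cite{BDB,FND} with a noncommutative Riesz product.

\smallskip
1. \emph{Short periods.} Let $\lambda^{\pm1}$ be the eigenvalues of $A$, with $|\lambda|>1$. The integers $p_d:=(\lambda^d-\lambda^{-d})/(\lambda-\lambda^{-1})$ satisfy
\[
A^d=p_dA-p_{d-1}I,\qquad A^d-A^{-d}=p_d(A-A^{-1}).
\]
Fix a large multiple $r$ of the period of $(p_d\bmod4)$. For $J\to\infty$ put
\[
m:=2r,\qquad T:=(2J+3)r,\qquad N:=|p_T|/2,\qquad\theta:=0.
\]
Then $N$ is even, so $\theta=0$ is admissible, and $A^{2T}\equiv I\bmod2N$. On $\mathcal H_N(0)$ the operator $\Op(e_k)$ depends only on $k\bmod2N$, and it has trace zero unless $k\in N\Z^2$. These operators span all operators on $\mathcal H_N(0)$, so $M^{2T}$ is a scalar.

Put $k:=(1,0)$, $k_i:=A^{mi}k$, and $Z_i:=\Op(e_{k_i})$ for $|i|\leq J$. Consider a nontrivial combination $\sum\varepsilon_ik_i$ with integers $|\varepsilon_i|\leq2$. It is nonzero since $|\lambda|^m>3$, and its norm is at most $C|\lambda|^{T-3r}<N$. Thus
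\begin{equation}\label{e:dissociate}
\text{no such combination lies in }N\Z^2.
\end{equation}
We have $Z_iZ_j=e(\vartheta_{i-j})Z_jZ_i$, where $\vartheta_d:=p_{md}\,\sigma(Ak,k)/N$. Using $A^{2T}\equiv I$ when $md>T$, we get
\begin{equation}\label{e:theta}
\|\vartheta_d\|\leq C|\lambda|^{-|md-T|},\qquad|md-T|\geq r,\qquad0<d\leq2J.
\end{equation}
The constants $C$ here depend only on $A$.

\smallskip
2. \emph{The Riesz product.} Put
\[
V:=(I+Z_{-J})\cdots(I+Z_J),\qquad\rho:=VV^*/\tr(VV^*).
\]
Let $\varepsilon_i$ be independent and uniform in $\{0,1\}$, and put $\xi_i:=\varepsilon_i\,e(\sum_{j<i}\varepsilon_j\vartheta_{i-j})$. Expand $V$ into ordered monomials. Inserting $Z_i$ into a monomial which does not contain it produces the phase in $\xi_i$. By \eqref{e:dissociate}, only matching monomials contribute to traces, so
\[
\tr(Z_i\rho)=\mathbb E\,\xi_i,\qquad\tr(Z_{i'}^*Z_i\rho)=\mathbb E\,\xi_i\overline{\xi_{i'}}\quad\text{for }i\neq i'.
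\]
By \eqref{e:theta}, $\Re\mathbb E\,\xi_i\geq\frac38$ if $r$ is large enough. Let $\ell=|i-i'|$ be fixed and $J$ large. Dropping from $\xi_i$ the terms with $|m(i-j)-T|\geq r\ell$, and doing the same for $\xi_{i'}$, changes these variables by $O(|\lambda|^{-\ell})$ and makes them independent. So their covariance is $O(|\lambda|^{-\ell})$.

Fix $L$, and put $g_L:=L^{-1}\sum_{0\leq i<L}e_{k_i}$ and $\rho_i:=M^{-mi}\rho M^{mi}$. For large $J$ and $-J\leq i\leq J-L$, the above gives a number $\gamma$ with $|\gamma|\leq1$, $\Re\gamma\geq\frac38$, and
\[
\tr\big(\Op(g_L-\gamma)^*\Op(g_L-\gamma)\rho_i\big)\leq C/L.
\]
Let $b:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac5{16},\infty)$. Then $b(\Re g_L)\leq256|g_L-\gamma|^2$. By the G\r arding inequality,
\begin{equation}\label{e:variance}
\tr\big(\Op(b(\Re g_L))\rho_i\big)\leq C/L+o(1)\quad\text{uniformly in }i.
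\end{equation}

3. \emph{A singular invariant state.} The sequence $\rho_i$ has period $2J+3$. Let $\rho'$ be its average over a period. Along a subsequence, the functionals $a\mapsto\tr(\Op(a)\rho')$ converge to a probability measure $\nu'$. By \eqref{e:variance}, $\nu'\{\Re g_L\leq\frac14\}\leq C/L$ for every $L$. The Lebesgue measure of this set tends to $1$ as $L\to\infty$, so $\nu'$ is singular. The density matrix $\rho'':=m^{-1}\sum_{0\leq s<m}M^{-s}\rho'M^s$ commutes with $M$. Its limit $\nu$ is an average of images of $\nu'$ under powers of $A$, so $\nu$ is singular too.

\smallskip
4. \emph{Passing to eigenfunctions.} Choose smooth $0\leq a_\ell\leq1$ with $\int a_\ell\,d\nu\leq4^{-\ell}$ and $\int a_\ell\,d\Leb\geq1-2^{-\ell}$ for $\ell\geq1$. The matrix $\rho''$ is a convex combination of projections onto eigenfunctions of $M$. So for each $Q$ and all large $J$ in our subsequence, there is a unit eigenfunction $u$ with
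\[
\sum_{\ell\leq Q}2^\ell\langle\Op(a_\ell)u,u\rangle\leq2.
\]
By the G\r arding inequality, each term is at least $-1/Q$ once $J$ is large, and then each term is at most $3$. Letting $Q\to\infty$ and extracting a subsequence, we obtain a semiclassical measure $\mu$ with $\int a_\ell\,d\mu\leq3\cdot2^{-\ell}$ for all $\ell$. This measure is singular.\qed

\end{document}
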